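# The Optimal Statistical and Computational Exponents for Smooth Optimal Transport Estimation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Vacher, Muzellec, Rudi, Bach and Vialard showed that the quadratic transport cost between two very smooth densities on $\mathbb R^d$ can be estimated to precision $\varepsilon$ from $\tilde O(\varepsilon^{-2})$ samples in time $\tilde O(\varepsilon^{-4})$. We determine both exponents for $s$-Hölder densities on smooth convex domains, for every $s>0$ and $d\ge2$. The minimax error from $n$ samples is $n^{-\gamma+o(1)}$, where
$$\gamma=\min\Big\{\frac12,\ \frac{4(s+1)}{4s+d},\ \frac{3(3s+2)}{6s+2d},\ \frac{2(s+1)^2}{2s+d}\Big\},$$
and it is attained in time $n^{1+o(1)}$. This rate is faster than the known rate of smooth plug-in estimators whenever the latter is slower than $n^{-1/2}$. We also find the optimal deterministic exponents when the densities can be evaluated or integrated.

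## 1 Introduction

Estimating $\mathrm{OT}(\mu,\nu)=\frac12W_2^2(\mu,\nu)$ from samples is hard in high dimension. For general compactly supported measures and $d>4$, the minimax error is $n^{-2/d}$ up to logarithms (Chizat et al., 2020; Manole and Niles-Weed, 2024). When the densities have $s$ derivatives, one can ask how many samples this saves and whether an efficient algorithm can realize the saving.

**State of the art.** On the statistical side, Manole et al. (2024), building on Niles-Weed and Berthet (2022), proved the rate $n^{-1/2}\vee n^{-2(s+1)/(2s+d)}$ for the transport cost between density estimates. This rate is parametric when $d\le 2s+4$. For $W_1$, Liang (2019) showed that such plug-in estimators are optimal up to logarithms.

On the computational side, Vacher et al. (2021) used kernel sums of squares for $s=m+1$, with $m>d$ an integer. Their running time is $\tilde O(\varepsilon^{-\max(4,7d/(m-d))})$ from samples, and $\tilde O(\varepsilon^{-7d/(m-d)})$ from exact integrals or density evaluations. Muzellec et al. (2021) extended the method to transport maps, and Lin et al. (2024) designed a specialized solver for it. For $0<s<1$ on the cube, Jacobs and Phillips (2026) obtained the time $\varepsilon^{-\max(2,(d+1+o(1))/(1+s))}$.

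**Contributions.** We give matching upper and lower exponents in the three scenarios considered by Vacher et al., with no relation imposed between $s$ and $d$. Put
$$\gamma_k=\frac{k(ks+2)}{2ks+(k-1)d},\qquad \gamma_{\rm a}=\frac{2(s+1)^2}{2s+d},\qquad \gamma_\star=\min(\gamma_2,\gamma_3,\gamma_{\rm a}),\qquad \gamma=\min(\tfrac12,\gamma_\star).$$

**Theorem 1.** *Let $\mu,\nu$ satisfy Assumption 1 for some $s>0$, and let $\eta>0$. Precision $\varepsilon$ on $\mathrm{OT}(\mu,\nu)$ is reached at the following costs.*

1. *(Exact integral) Time $O(\varepsilon^{-d/(2s+2)-\eta})$.*
2. *(Evaluation) Time $O(\varepsilon^{-d/s-\eta})$, with $O(\varepsilon^{-d/s})$ evaluations of the densities.*
3. *(Sampling, mean absolute error) Time and number of samples $O(\varepsilon^{-1/\gamma-\eta})$. If $\gamma_\star>1/2$, then $O(\varepsilon^{-2})$ samples suffice.*

*The exponents $d/(2s+2)$ and $d/s$ cannot be lowered by any deterministic algorithm, and $1/\gamma$ cannot be lowered by any estimator.*

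For $s\ge2$, the sampling exponent is $1/\gamma=\max\big(2,\frac{4s+d}{4s+4}\big)$. The time is then $\varepsilon^{-2-\eta}$ as soon as $s\ge d/4-2$, which covers the whole range of Vacher et al. The other two regimes occur at low smoothness. For example, $\gamma=\min(\frac12,\frac{15}{2d+6})$ when $s=1$, and $\gamma=\gamma_{\rm a}$ when $s=1/2$ and $d$ is large. In all cases $\gamma_\star$ exceeds the plug-in exponent $2(s+1)/(2s+d)$.

We assume that the supports are known, convex and smooth. Vacher et al. state their theorem for all bounded convex supports. Their proof, however, uses potentials that are smooth up to the boundary, and the result it invokes (De Philippis and Figalli, 2014, Theorem 3.3) provides this only on smooth uniformly convex domains. Appendix D assumes only smooth potentials and improves their sampling time to $\tilde O(\varepsilon^{-\max(2,4d/(m+3))})$. It also shows that Theorem 1 cannot hold uniformly over unknown convex supports.

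Our results concern exponents. We do not determine the subpolynomial factors, and the constants may be very large.

## 2 Sketch of the result and derivation of the estimator

With $c(x,y)=\frac12|x-y|^2$,
$$\mathrm{OT}(\mu,\nu)=\max\Big\{\int u\,d\mu+\int v\,d\nu\ :\ u(x)+v(y)\le c(x,y)\text{ on }X\times Y\Big\}.\tag{1}$$
For optimal $(u,v)$, the optimal map is $T=\mathrm{id}-\nabla u=\nabla\phi$ with $\phi$ convex, and $T^{-1}=\mathrm{id}-\nabla v$.

We correct a plug-in estimate by unbiased estimates of the terms of a Taylor expansion. For integral functionals this idea goes back to Bickel and Ritov (1988), Birgé and Massart (1995) and Kerkyacharian and Picard (1996). Discarding some products of resolution levels is also central in Robins et al. (2008). The work here lies in bounding the derivatives of $\mathrm{OT}$ and in evaluating them quickly.

**Preliminary step: scales and pilot.** Fix $0<\gamma'<\gamma_\star$ and dyadic numbers $h_-\le h_+$ with
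$$h_+\asymp n^{-1/(2s+d)},\qquad h_-\asymp\min\big(h_+,\,n^{-\gamma'/(2s+2)}\big).$$
Since $\gamma'<\gamma_{\rm a}$, there is $c_0>0$ such that
$$h_+^{s+1}/h_-\lesssim n^{-c_0}.\tag{2}$$
Let $K=\lceil 2/c_0\rceil$. Take $K+1$ independent batches of $n$ samples from each measure, with empirical measures $(\mu_n^i,\nu_n^i)$ for $0\le i\le K$.

Section 3 defines smoothing operators $P_h$ and their differences $\Delta_h=P_h-P_{2h}$. The pilot is $(\hat f,\hat g)=P_{h_+}(\mu^0_n,\nu^0_n)$. Let $\mathcal H$ be the set of dyadic numbers in $[h_-,h_+]$, and put
$$\xi_{h_+}=P_{h_+}(\mu,\nu)-(\hat f,\hat g),\qquad \xi_h=\Delta_h(\mu,\nu)\quad(h<h_+).$$
Then $P_{h_-}(\mu,\nu)=(\hat f,\hat g)+\sum_{h\in\mathcal H}\xi_h$. Replacing $(\mu,\nu)$ by batch $i\ge1$ gives an unbiased estimate $\hat\xi^i_h$ of $\xi_h$.

**The main step: selecting terms of the expansion.** Let $\Lambda_k$ be the $k$-th derivative of $\mathrm{OT}$ at the pilot, a symmetric $k$-linear form. Put $\tau(h)=n^{-1/2}h^{1-d/2}$. For $\mathbf h\in\mathcal H^k$ with $k\geq2$, relabelled so that $h_1$ is smallest, define
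$$S(\mathbf h)=h_1^{s+2}\prod_{i\ge2}\frac{h_i^{s+1}}{h_1},\qquad N(\mathbf h)=\frac{h_1^2}{\sqrt n}\prod_{i\ge2}\frac{\tau(h_i)}{h_1}.$$
We will see that $S$ controls the term $\Lambda_k(\xi_{h_1},\dots,\xi_{h_k})$, and that $N$ controls the noise of its estimate. We therefore keep the tuples in $\mathcal I_k=\{\mathbf h:N(\mathbf h)\le S(\mathbf h)\}$, with $\mathcal I_1=\mathcal H$:
$$\widehat{\mathrm{OT}}=\mathrm{OT}(\hat f,\hat g)+\sum_{k=1}^K\frac1{k!}\sum_{\mathbf h\in\mathcal I_k}\Lambda_k\big(\hat\xi^1_{h_1},\dots,\hat\xi^k_{h_k}\big).\tag{3}$$
The output is clipped to $[0,\max c]$. It is set to $0$ if the pilot is not positive or the computation exceeds its time budget.

**Computing the estimator.** A uniform grid of step $h_-$ may have far more than $n$ cells. However, the functions involved in (3) vary on scales finer than $h_+$ only near the data. They can be stored on an adaptive mesh of almost linear size, and each term of (3) requires a bounded number of linear elliptic solves.

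### 2.1 Theoretical guarantees

The norm of $\mathcal C^s$ is the maximum of the sup norms of the derivatives of order at most $\lceil s\rceil-1$ and of the Hölder constant, of exponent $s+1-\lceil s\rceil$, of the highest ones. Thus $\mathcal C^{m+1}=C^{m,1}$.

**Assumption 1.** *Let $d\ge2$, $s>0$ and $M>1$.*

*a) $X,Y\subset\mathbb R^d$ are known bounded open convex sets with $C^\infty$ boundaries.*

*b) $\mu,\nu$ have densities $f,g\ge1/M$ on $X,Y$, with $\mathcal C^s$ norms at most $M$.*

Time is counted in operations on real numbers. Elementary functions, integer parts, the gauge functions of $X$ and $Y$, and oracle calls have unit cost. The exact-integral oracle returns $\int\psi\,d\mu$ or $\int\psi\,d\nu$ for a chosen $\psi$. We call it on products of bumps and polynomials, whereas Vacher et al. integrate Sobolev kernels.

**Theorem 2.** *Under Assumption 1, for every $\eta>0$,*
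$$\mathbb E|\widehat{\mathrm{OT}}-\mathrm{OT}(\mu,\nu)|\le C\big(n^{-1/2}+n^{-\gamma'+\eta}\big).$$
*An approximation of $\widehat{\mathrm{OT}}$ with the same guarantee can be computed in time $O(n^{1+\eta})$.*

**Theorem 3.** *Let $X=Y$ have volume one and let $M\ge2$. For every $\eta>0$, any estimator based on $n$ samples from each measure has worst-case mean absolute error at least a constant times*
$$\max\big(n^{-1/2},\,n^{-\gamma_2},\,n^{-\gamma_3},\,n^{-\gamma_{\rm a}-\eta}\big).$$
*A deterministic algorithm using $n$ exact integrals has worst-case error $\gtrsim n^{-(2s+2)/d}$. One using $n$ evaluations has worst-case error $\gtrsim n^{-s/d}$.*

## 3 Notations and background

Throughout, $n$ is large and scales $h$ lie in $[1/n,1]$. Constants may depend on $d,s,M,X,Y$ and on fixed parameters such as orders of differentiation. They never depend on $n$, $h$, the densities or the data.

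We write $A\prec B$ if $A\le C_\eta n^\eta B$ for every $\eta>0$. We write $w=O_h(B)$ if $\|D^rw\|_\infty\prec Bh^{-r}$ for every integer $r\ge0$.

A pair of probability densities on $X,Y$ is *regular* if both are at least $1/(2M)$ and are bounded in $\mathcal C^r$ for each $r<s$. It is *$h$-regular* if, in addition, their derivatives of every order $r$ are bounded by $C_rh^{-r}$. This property is preserved by convex combinations and by decreasing $h$.

The next statement follows from known regularity theory, as shown in Appendix A.

**Proposition 4.** *For a regular pair, $T:\bar X\to\bar Y$ is a diffeomorphism, $C^{-1}I\preceq DT\preceq CI$, and the normalized potentials are bounded in $\mathcal C^{2+r}$ for each $r<s$.*

*For an $h$-regular pair, $\|D^{r+1}T\|_\infty\le C_rh^{-r}$ for all $r \geq 0$. Moreover, the potentials depend smoothly, in every $C^r$ norm, on the coefficients of finitely many smooth mean-zero perturbations of the densities.*

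**Neumann problems.** Let $A$ be a symmetric, uniformly elliptic matrix field that is bounded in some Hölder norm and satisfies $|D^rA|\le C_rh^{-r}$. Suppose that
$$\int_XA\nabla w\cdot\nabla\zeta=\int_X(G\cdot\nabla\zeta+\alpha\zeta)\qquad\text{for all }\zeta\in H^1(X).\tag{4}$$
We use two classical estimates, valid for $2\le p<\infty$. First, when $\alpha=0$ (Auscher and Qafsaoui, 2002),
$$\|\nabla w\|_{L^p}\le C_p\|G\|_{L^p}.\tag{5}$$
Second, let $x\in\bar X$, $\ell\le h$ and $D_x=B(x,\ell)\cap X$. The interior and boundary regularity estimates (Agmon et al., 1959), rescaled to the unit ball, give
$$\ell^r|D^r\nabla w(x)|\lesssim \ell^{-d/p}\|\nabla w\|_{L^p(D_x)}+\max_{i\le r+2}\ \ell^i\sup_{D_x}\big(|D^iG|+\ell|D^i\alpha|\big).\tag{6}$$
Taking $\ell=h$ and $p$ large, we obtain
$$\alpha=0\ \text{ and }\ G=O_h(B)\quad\Longrightarrow\quad\nabla w=O_h(B).\tag{7}$$

The *flux* of a smooth mean-zero function $\alpha$ is $a=\nabla w$, where $w$ solves (4) with $A=I$ and $G=0$. So $\int\alpha\zeta=\int a\cdot\nabla\zeta$ and $\alpha=-\operatorname{div}a$. We say that $\alpha$ has *size $B$ at scale $h$* if $a=O_h(B)$. It then has size $B$ at every finer scale as well. The same terms apply on $Y$ and to pairs $\xi=(\alpha,\beta)$.

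**Smoothing operators.** Fix $x_0\in X$. For dyadic $h\le1$, consider the centres $z\in(x_0+h\mathbb Z^d)\cap X$. By convexity, the balls $B(z,Rh)$ cover $\bar X$ for some constant $R\ge1$. Take rescaled copies of a nonnegative bump, equal to $1$ on $B(z,Rh)$ and supported in $B(z,2Rh)$. Dividing them by their sum gives a partition of unity $(\chi_z)$.

Let $m_z$ be the vector of monomials in $(x-z)/h$ of degree at most $\lceil s\rceil+1$. Then $\Gamma_z=\int_X\chi_zm_zm_z^\top\asymp h^dI$. For a measure or function $\pi$, set
$$\Pi_z\pi=m_z^\top\Gamma_z^{-1}\int\chi_zm_z\,d\pi,\qquad P_h\pi=\sum_z\chi_z\,\Pi_z\pi,\qquad P_2\pi=\frac{\pi(X)}{|X|}.$$
The kernel of $P_h$ is symmetric, vanishes at distances larger than $Ch$, and has derivatives of order $r$ bounded by $C_rh^{-d-r}$. For $h\le1$, $P_h$ reproduces polynomials of degree $\lceil s\rceil+1$. By symmetry it also preserves mass.

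Note that $\tau$ is nonincreasing, that $\tau(h)\lesssim h^{s+1}$ for $h\ge h_+$, and that $\tau(h)\gtrsim h^{s+1}$ for $h\le h_+$. The following lemma is proved in Appendix B.

**Lemma 5.**

*(a) $\|P_hU\|_\infty\lesssim\|U\|_\infty$ and $\|\Delta_hU\|_\infty\lesssim h\|\nabla U\|_\infty$.*

*(b) $\Delta_h(\mu,\nu)$ has size $h^{s+1}$ at scale $h$. For $h$ below a constant, $P_h(\mu,\nu)$ is $h$-regular and $|\mathrm{OT}(P_h\mu,P_h\nu)-\mathrm{OT}(\mu,\nu)|\prec h^{2s+2}$.*

*(c) There is an event $\mathcal E$, determined by batch $0$ and of probability at least $1-1/n$, on which the following holds. The size and regularity claims of (b) hold for $(\mu_n^0,\nu_n^0)$ at scales $h\ge h_+$, and each $\xi_h$ with $h\in\mathcal H$ has size $h^{s+1}$ at scale $h$.*

*(d) Fix batch $0$ in $\mathcal E$ and $h\in\mathcal H$. There is a random pair $Z_h$, always of size $\tau(h)$ at scale $h$, such that $\mathbb E\,L(\hat\xi^i_h)^2\prec\mathbb E\,L(Z_h)^2$ uniformly over linear forms $L$.*

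## 4 Derivatives of optimal transport at a given scale

High derivatives of $\mathrm{OT}$ involve more derivatives of the densities than Assumption 1 controls. The next result shows that each additional order costs only one factor $1/h$. The first-order linearization used in its proof is known; see González-Sanz and Sheng (2024) and Caja-Lopez et al. (2026), who also study the second variation of the cost.

**Theorem 6.** *Let $(f,g)$ be $h$-regular, and let $\xi_i=(\alpha_i,\beta_i)$ have size $B_i$ at scale $h$ for $1\le i\le k$. Let $T_t$ be the optimal map of $(f_t,g_t)=(f,g)+\sum_it_i\xi_i$. Then*
$$\partial_{t_1}\cdots\partial_{t_k}T_t\big|_{t=0}=O_h\big(h^{1-k}B_1\cdots B_k\big).$$

**Proof.** By homogeneity we may assume $B_i=h$. The fluxes then satisfy $a_i,b_i=O_h(h)$, and $\alpha_i=O_h(1)$.

Write $H_t=DT_t$. For $\chi\in C^\infty(\bar Y)$, differentiate the identity $\int\chi(T_t)f_t=\int\chi g_t$ in $t_i$:
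$$\int_X f_t\,\nabla\chi(T_t)\cdot\partial_iT_t+\int_X\chi(T_t)\,\alpha_i=\int_Y\nabla\chi\cdot b_i .$$
Put $\zeta=\chi\circ T_t$, so that $\nabla\chi(T_t)=H_t^{-1}\nabla\zeta$, and change variables on the right. For every test function $\zeta$,
$$\int_XA_t\,\partial_iT_t\cdot\nabla\zeta=\int_XG_{i,t}\cdot\nabla\zeta,\qquad A_t=f_tH_t^{-1},\quad G_{i,t}=(\det H_t)H_t^{-1}\,b_i\circ T_t-a_i.$$

For $I\subset\{1,\dots,k\}$, let $\partial_I$ denote the mixed derivative at $t=0$. Pick $i\in I$ and apply $\partial_{I\setminus i}$ with $\zeta$ fixed:
$$\int_XA_0\,\partial_IT\cdot\nabla\zeta=\int_X\Big(\partial_{I\setminus i}G_i-\sum_{\emptyset\ne J\subset I\setminus i}\partial_JA\ \partial_{I\setminus J}T\Big)\cdot\nabla\zeta.\tag{8}$$

We prove $\partial_IT=O_h(h)$ by induction on $|I|\ge1$. Let $J\subset I\setminus i$. By Proposition 4 and the induction hypothesis, $\partial_JH=O_h(1)$. Since $H_0$ is uniformly elliptic, $\partial_JA$ and $\partial_J((\det H)H^{-1})$ are also $O_h(1)$.

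Next, $\partial_J(b_i\circ T)$ is a sum, over the partitions $J=J_1\cup\dots\cup J_q$, of the terms
$$(D^qb_i)(T_0)\,[\partial_{J_1}T,\dots,\partial_{J_q}T]=O_h(h^{1-q}h^q)=O_h(h).$$
Here composition with $T_0$ preserves $O_h$ bounds, by Proposition 4.

The bracket in (8) is therefore $O_h(h)$. The field $\partial_IT$ is a gradient, and $A_0$ satisfies the hypotheses preceding (4). So (7) gives $\partial_IT=O_h(h)$. ∎

**Corollary 7.** *In the same setting, let $k\ge2$ and let $\Lambda_k$ be the $k$-th derivative of $\mathrm{OT}$ at $(f,g)$. For each $i$ there are functions $U,V$, not depending on $\xi_i$, such that*
$$\Lambda_k(\xi_1,\dots,\xi_k)=\int U\alpha_i+\int V\beta_i,\qquad\|\nabla U\|_\infty+\|\nabla V\|_\infty\prec h^{2-k}\prod_{l\ne i}B_l.$$
*In particular, $|\Lambda_k(\xi_1,\dots,\xi_k)|\prec h^{2-k}B_1\cdots B_k$.*

**Proof.** The function $t\mapsto\mathrm{OT}(f_t,g_t)=\frac12\int|x-T_t|^2f_t$ is smooth. By (1), the potentials give a subgradient, so its derivative in $t_i$ is $\int u_t\alpha_i+\int v_t\beta_i$.

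Differentiate in the other variables. Apply Theorem 6 to $\nabla u_t=\mathrm{id}-T_t$ and, exchanging $X$ and $Y$, to $\nabla v_t$. The last claim follows from $\int U\alpha_i=\int\nabla U\cdot a_i$. ∎

## 5 Truncating the expansion

Put $e_n=n^{-\gamma'}+n^{-1/2}h_+$. We first show that every term of the expansion is either small or accurately estimated.

**Lemma 8.** *For $k\ge2$ and $\mathbf h\in\mathcal H^k$, we have $\min(S(\mathbf h),N(\mathbf h))\lesssim e_n$.*

**Proof.** We begin by checking that $\gamma_q\ge\gamma_\star$ for $q\ge4$. The difference $\gamma_q-\gamma_3$ has the sign of
$$6qs^2+d\big((2q-3)s-2\big),$$
which is positive if $s\ge2/5$. The difference $\gamma_q-\gamma_{\rm a}$ has the sign of
$$2qs^2(q-4-2s)+d\big(2+s(q-2)^2-2s^2(q-1)\big).$$
If $s\le2/5$, the first term exceeds $-2$ and the second is at least $2d$.

If $h_-=h_+$, then $S\le h_-^{2s+2}\lesssim n^{-\gamma'}$. Otherwise $h_-^{2s+2}\asymp n^{-\gamma'}$. In the coordinates $\log h_i$, the region $h_-\le h_1\le h_i\le h_+$ is a pyramid over a cube, and $\log S$ and $\log N$ are affine. The minimum of two affine functions attains its maximum over a polytope on an edge, so we only examine the edges.

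By (2), each factor $h_i^{s+1}/h_1$ of $S$ is $\lesssim1$. So is each factor $\tau(h_i)/h_1$ of $N$ with $h_i=h_+$.

*Edges of the base.* Here $h_1=h_-$, one other coordinate is free, and the remaining ones equal $h_-$ or $h_+$. If one of the remaining ones equals $h_-$, then $S\lesssim h_-^{2s+2}$. If none does, then
$$N\lesssim n^{-1/2}h_-\tau(h_-)=n^{-1}h_-^{2-d/2}\lesssim h_-^{2s+2},$$
where the last step uses $\gamma'\le\gamma_2$.

*Edges through the apex.* Here $q\ge1$ coordinates share a value $h$ and the others equal $h_+$. Hence
$$S\lesssim h^{qs+2},\qquad N\lesssim n^{-q/2}h^{2-(q-1)d/2}.$$
For $q=1$ this gives $N\lesssim n^{-1/2}h_+$. For $q\ge2$, both right-hand sides equal $n^{-\gamma_q}$ at $h=n^{-q/(2qs+(q-1)d)}$. Below this value, $S\lesssim n^{-\gamma_q}$. Between this value and $1$, $N\lesssim\max(n^{-\gamma_q},n^{-1})\lesssim e_n$. ∎

**Proof of the error bound in Theorem 2.** The complement of $\mathcal E$ contributes $O(1/n)$, so we fix batch $0$ in $\mathcal E$.

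*Step 1. Bias.* By Lemma 5(b), replacing $(\mu,\nu)$ by $P_{h_-}(\mu,\nu)$ changes $\mathrm{OT}$ by $\prec n^{-\gamma'}$.

The segment from the pilot to $P_{h_-}(\mu,\nu)$ consists of $h_-$-regular pairs. Its direction $\sum_h\xi_h$ has size $h_+^{s+1}$ at scale $h_-$. By Corollary 7 and (2), the remainder of the Taylor expansion of order $K$ is
$$\prec h_-^2\,(h_+^{s+1}/h_-)^{K+1}\lesssim1/n.$$
Corollary 7 at scale $h_1$ gives $|\Lambda_k(\xi_{h_1},\dots,\xi_{h_k})|\prec S(\mathbf h)$. By Lemma 8, each discarded term is $\prec e_n$.

*Step 2. The linear term.* Its error is
$$\int P_{h_-}\hat u\,d(\mu^1_n-\mu)+\int P_{h_-}\hat v\,d(\nu_n^1-\nu),$$
where $\hat u,\hat v$ are the potentials of the pilot. By Lemma 5(a), the standard deviation is $O(n^{-1/2})$.

*Step 3. The other retained terms.* Relabel so that $h_1\le\dots\le h_k$. The error of the term is $\sum_iE_i$, where
$$E_i=\Lambda_k\big(\xi_{h_1},\dots,\xi_{h_{i-1}},\ \hat\xi^i_{h_i}-\xi_{h_i},\ \hat\xi^{i+1}_{h_{i+1}},\dots,\hat\xi^k_{h_k}\big).$$
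The arguments are independent. To bound $\mathbb EE_i^2$, Lemma 5(d) therefore lets us replace those of index $l>i$, one at a time, by independent copies of $Z_{h_l}$. We condition on these copies and apply Corollary 7 to slot $i$ at scale $h_1$.

If $h_i<h_+$, the resulting variable is $\int\Delta_{h_i}U\,d(\mu^i_n-\mu)+\int\Delta_{h_i}V\,d(\nu_n^i-\nu)$. By Lemma 5(a),
$$(\mathbb EE_i^2)^{1/2}\prec N_i:=n^{-1/2}\,h_i\,h_1^{2-k}\prod_{l<i}h_l^{s+1}\prod_{l>i}\tau(h_l).$$
We have $N_1=N(\mathbf h)$ and $N_{i+1}/N_i=h_i^sh_{i+1}/\tau(h_{i+1})\lesssim1$. So $N_i\lesssim e_n$ by Lemma 8.

If $h_i=h_+$, the same argument applies with $P_{h_+}$ in place of $\Delta_{h_i}$, after subtracting constants from $U$ and $V$. The factor $h_i$ is lost, but now $\tau(h_l)\asymp h_+^{s+1}$ for all $l>i$. Thus
$$(\mathbb EE_i^2)^{1/2}\prec n^{-1/2}h_1\,(h_+^{s+1}/h_1)^{k-1}\lesssim n^{-1/2}h_+.$$

*Conclusion.* There are $O(\log^Kn)$ terms, so the mean error is at most $Cn^{-1/2}+C_\eta n^\eta e_n$ for every $\eta>0$. Since $h_+$ is a negative power of $n$, the bound follows. ∎

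The running time is established in Appendix C.

## 6 Lower bounds

We use two priors with matching moments, as in Lepski et al. (1999). Radial perturbations make the transport cost exactly additive over small balls.

**Radial perturbations.** Place $m\asymp\rho^{-d}$ disjoint balls $B(x_j,\rho)$ in $X$. Given profiles $a_j,b_j\in C_c^\infty(\frac14,\frac34)$ with small derivatives, let
$$f(x)=1+a_j'(|x-x_j|^d/\rho^d),\qquad g(x)=1+b_j'(|x-x_j|^d/\rho^d)$$
on the $j$-th ball, and let $f=g=1$ elsewhere. The mass of each ball is unchanged.

The monotone radial rearrangements are the identity near the centre and the boundary of each ball. They glue to a smooth map with symmetric positive definite Jacobian. This map is the gradient of a convex function, hence optimal. With $R(p)=p^{1/d}$, we get
$$\mathrm{OT}(f,g)=|B(0,1)|\,\rho^{d+2}\sum_j\Phi(a_j,b_j),\qquad \Phi(a,b)=\frac12\int_0^1\big(R\circ(\mathrm{id}+a)^{-1}-R\circ(\mathrm{id}+b)^{-1}\big)^2.\tag{9}$$

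Fix $\psi\in C_c^\infty(\frac14,\frac34)$ with $\psi\ge0$ and $\psi=1$ on $[\frac13,\frac23]$. A change of variables and an integration by parts give
$$\Phi(\theta\psi,0)=\frac12\int\big(R(p+\theta\psi)-R(p)\big)^2(1+\theta\psi')\,dp=\frac{\theta^2}2\int R'^2\psi^2+\frac{\theta^3}6\int R'R''\psi^3+O(\theta^4).\tag{10}$$
Both coefficients are nonzero, since $R'R''<0$ for $d\ge2$.

Now take a single fixed ball, a small fixed $\theta_0>0$, and the two values $\theta_0$ and $\theta_0+cn^{-1/2}$. By (10), their costs differ by $\gtrsim n^{-1/2}$. The Kullback divergence between the two sample laws is $O(c^2)$. This proves the lower bound $n^{-1/2}$.

**Lemma 9.** *Fix $k\ge2$. Let $\rho=n^{-k/(2ks+(k-1)d)}$ and $\theta=c\rho^s$, with $c$ a small constant. Let $a,b$ be profiles whose density perturbations have sufficiently small $\mathcal C^s$ norm. Then the minimax error is $\gtrsim\rho^2|D|$, where*
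$$D=\sum_{i=0}^k(-1)^i\binom ki\Phi(a+i\theta\psi,b).$$

**Proof.** By the bound just proved, we may assume $\rho^2|D|\ge n^{-1/2}$. In ball $j$ use the profiles $(a+i_j\theta\psi,b)$, with independent $i_j\in\{0,\dots,k\}$. These pairs satisfy Assumption 1. The first prior gives weight $2^{1-k}\binom ki$ to each even $i$, and the second does so for each odd $i$. The two priors have the same moments of order less than $k$.

By (9), the prior means of $\mathrm{OT}$ differ by $\asymp\rho^2|D|$. Since $\Phi$ changes by $O(\theta)$ as $i$ varies, the prior standard deviations are $O(\rho^{2+d/2}\theta)$. This is $o(n^{-1/2})$, because $n\rho^{2s+d}=\rho^{d/k}$.

It remains to compare the two laws of the data. The sample from $\nu$ and the numbers $n_j$ of $\mu$-points in the balls have the same law under all hypotheses, so we condition on them.

Within a ball, the likelihood ratio of one point with respect to the case $i=0$ is $1+i\theta\omega$, where $\omega$ is bounded and centred. Let $L_0,L_1$ be the two mixture likelihood ratios of the $n_j$ points. The atom at $i=0$ gives $L_0\ge2^{1-k}$. Expanding the products and using orthogonality, the squared Hellinger distance in this ball is at most
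$$2^{k-1}\,\mathbb E(L_0-L_1)^2\lesssim\sum_{r\ge k}\binom{n_j}r(C\theta)^{2r}.$$
We have $\mathbb E\binom{n_j}r\le(Cn\rho^d)^r/r!$. Summing over the balls, the total squared Hellinger distance is $\lesssim\rho^{-d}(n\rho^d\theta^2)^k=c^{2k}$.

For small $c$, no test separates the two priors reliably. By Chebyshev's inequality, an estimator with error much smaller than $\rho^2|D|$ would give such a test. ∎

**Proof of Theorem 3.**

*The exponents $\gamma_2$ and $\gamma_3$.* Take $a=b=0$ and $k\in\{2,3\}$. By (10), $|D|\asymp\theta^k$, and $\rho^{2+ks}=n^{-\gamma_k}$.

*The exponent $\gamma_{\rm a}$.* We give both densities a fine oscillation, whose alignment depends on the hidden index $i$. Fix a nonzero $\chi\in C_c^\infty(\frac13,\frac23)$, and put
$$\Omega(p)=\chi(p)\sin(\pi p/\theta),\qquad\lambda=c\,\theta(\rho\theta)^s.$$
The profile $\lambda\Omega$ perturbs the density by a function whose $r$-th derivatives are $O(c(\rho\theta)^{s-r})$. It is therefore admissible in Lemma 9.

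For $\sigma,\sigma'\in[0,1]$, let $a_i=i\theta\psi+\sigma\lambda\Omega$ and $b=\sigma'\lambda\Omega$. Write $x=(\mathrm{id}+a_i)^{-1}(p)$ and $y=(\mathrm{id}+b)^{-1}(p)$. Differentiating (9),
$$\partial_\sigma\partial_{\sigma'}\Phi(a_i,b)=-\lambda^2\int_0^1\frac{R'(x)\Omega(x)}{1+a_i'(x)}\,\frac{R'(y)\Omega(y)}{1+b'(y)}\,dp.$$
Near the support of $\chi$, we have $x=p-i\theta+O(\lambda)$ and $y=p+O(\lambda)$, with $\lambda=o(\theta)$. Hence, uniformly in $\sigma$ and $\sigma'$,
$$\partial_\sigma\partial_{\sigma'}\Phi(a_i,b)=-\lambda^2\Big(\frac{(-1)^i}2\int R'^2\chi^2+o(1)\Big).$$
Multiply by $(-1)^i\binom ki$, sum over $i$, and integrate over $[0,1]^2$. At one of the four corners, the profiles $(\sigma\lambda\Omega,\sigma'\lambda\Omega)$ must have $|D|\gtrsim\lambda^2$.

Lemma 9 gives the lower bound $\rho^2\lambda^2\asymp\rho^{2(s+1)^2}$. The corresponding exponent of $1/n$ tends to $\gamma_{\rm a}$ as $k\to\infty$.

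*Exact integrals.* Run the algorithm on the uniform pair. Take $m=2n$ balls and the profiles $(t_jc\rho^s\psi,0)$, with $t\in[-1,1]^m$. The answers are unchanged when $t$ satisfies $n$ homogeneous linear equations. An extreme point of the resulting polytope has at least $n$ coordinates equal to $\pm1$. By (9) and (10), its cost is $\gtrsim\rho^{2s+2}\asymp n^{-(2s+2)/d}$, while the uniform pair has cost $0$.

*Evaluations.* Run the algorithm on the single-ball pair with parameter $\theta_0$. Its potential $u$ is not constant, so there are fixed balls $B_\pm$ with $\inf_{B_+}u>\sup_{B_-}u$. Each contains $n$ disjoint cubes of side $\asymp n^{-1/d}$ that receive no query. Add bumps of height $cn^{-s/d}$ to $f$ in the cubes of $B_+$, and subtract the same bumps in those of $B_-$. The answers are unchanged, and by (1) the cost increases by $\gtrsim n^{-s/d}$. ∎

## Appendix A. Proof of Proposition 4

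We use two published results.

- (Caffarelli, 1992.) For bounded convex $X,Y$ and densities between two positive constants, $T$ is Hölder continuous on $\bar X$. The exponent and the norm depend only on $X$, $Y$ and those constants.
- (Chen et al., 2021, Theorem 1.1.) Suppose also that the boundaries are $C^{1,1}$, and that $q\in C^r(\bar X)$ is positive, with $0<r<1$. Then a convex solution of $\det D^2\phi=q$, $\nabla\phi(X)=Y$ belongs to $C^{2+r}(\bar X)$.

**Local inversion.** Let $\varrho$ be a smooth defining function of $Y$. The function $\varrho\circ\nabla\phi$ is negative in $X$ and vanishes on $\partial X$. So $\nabla\varrho(\nabla\phi)$ is a positive multiple of $(D^2\phi)^{-1}\mathbf n$, where $\mathbf n$ is the outer normal. The boundary condition $\varrho(\nabla\phi)=0$ is therefore oblique. On smooth domains, Schauder theory then extends the second result to all noninteger $r>0$.

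For a smooth positive $g$, extended beyond $\bar Y$, consider the map
$$(\phi,b)\mapsto\big(\log\det D^2\phi+\log g(\nabla\phi)+b,\ \varrho(\nabla\phi)|_{\partial X}\big)$$
from $(C^{2+r}/\mathbb R)\times\mathbb R$ to $C^r\times C^{1+r}(\partial X)$. It is smooth near a solution. Its derivative is an oblique elliptic problem without zeroth-order terms, augmented by the constant $b$. This derivative has index zero (Gilbarg and Trudinger, 2001, Section 6.7). It is injective by the maximum principle and Hopf's lemma, hence invertible.

The implicit function theorem gives a solution for nearby densities, depending smoothly on them as in the statement. Its gradient is injective and sends $\partial X$ into $\partial Y$, so it maps $X$ onto $Y$. Conservation of mass forces $b=0$, and Brenier's theorem identifies the solution with the optimal potential.

**Uniform bounds.** Taking $g$ constant above shows that $q\mapsto\phi$ is continuous from $C^r$ to $C^{2+r}/\mathbb R$. It is therefore bounded on compact sets of positive functions of integral $|Y|$.

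For regular pairs, Caffarelli's theorem shows that $q=f/(g\circ T)$ stays in such a compact set for some $r>0$. Then $T$ is bounded in $C^{1+r}$, so $q$ stays in a compact subset of $C^{r'}$ for every $r'<\min(s,1+r)$. Iterating bounds $\phi$ in $\mathcal C^{2+r}$ for every $r<s$. The lower bound on $DT$ follows from $\det DT=q$. The same arguments apply to $v$.

**Bounds at scale $h$.** For an $h$-regular pair and $x\in\bar X$, consider
$$z\mapsto h^{-2}\big(\phi(x+hz)-\phi(x)-hz\cdot T(x)\big).$$
On the part of $B(0,2)$ inside the rescaled domain, this function is uniformly convex and bounded in $C^{2+r}$ for a fixed $r>0$. It solves a Monge–Ampère equation with a uniformly oblique boundary condition, and the data are bounded in every $C^k$. Differentiating the problem and applying local Schauder estimates bounds all its derivatives at $0$. Scaling back gives $|D^{k+1}T(x)|\le C_kh^{-k}$. ∎

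## Appendix B. Proof of Lemma 5

**A criterion for size.** Suppose that $\|D^r\alpha\|_\infty\le C_rBh^{-r}$ for all $r$. Suppose also that $\alpha$ is a sum of mean-zero functions, each bounded by $CB$ and supported in a ball of radius $Ch$, and that these balls have bounded overlap. We claim that $\alpha$ has size $Bh$ at scale $h$.

Poincaré's inequality on convex sets gives $|\int\alpha\zeta|\lesssim Bh\|\nabla\zeta\|_{L^1}$. By Hahn–Banach, $\int\alpha\zeta=\int G\cdot\nabla\zeta$ with $\|G\|_\infty\lesssim Bh$. By (5), the flux has $L^p$ norm $\lesssim Bh$ for every $p$. Applying (6) to the equation defining the flux proves the claim.

**(a)** This follows from the kernel bounds and $\Delta_h1=0$.

**(b)** Subtracting a Taylor polynomial gives $\|D^r\Delta_hf\|_\infty\lesssim h^{s-r}$. Moreover,
$$f-P_hf=\sum_z\chi_z(f-\Pi_zf)$$
is a sum of mean-zero pieces bounded by $Ch^s$. The criterion therefore applies to $\Delta_hf=(f-P_{2h}f)-(f-P_hf)$ with $B=h^s$.

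Summing the derivative bounds over scales, and using $\|f-P_hf\|_\infty\lesssim h^s$, gives $h$-regularity.

By (1), the difference of the two costs lies between the two values of $\int u(f-P_hf)+\int v(g-P_hg)$ obtained with the potentials of either pair. By orthogonality and Proposition 4, for every $r<s$,
$$\Big|\int u(f-P_hf)\Big|=\Big|\sum_z\int\chi_z(u-\Pi_zu)(f-\Pi_zf)\Big|\lesssim h^{2+r+s}.$$

**(c)** For $h\ge h_+$, partition $\mathbb R^d$ into cubes $Q$ of side $h$. Since $nh_+^d$ is a positive power of $n$, Bernstein's inequality and a union bound give, with probability $1-e^{-c\log^2n}$,
$$\Big|\int_Q\chi_zm_z\,d(\mu_n^0-\mu)\Big|\le(h^d/n)^{1/2}\log n.$$
This holds simultaneously for all such $h$ and $Q$, and all centres of scale $h$ or $2h$.

Apply the criterion to the pieces $\Delta_h(1_Q(\mu_n^0-\mu))$, with $B=(nh^d)^{-1/2}\log n$. It shows that $\Delta_h(\mu^0_n-\mu)$ has size $\tau(h)\le\tau(h_+)\asymp h_+^{s+1}$. Together with (b), this gives the size claims.

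The $\mathcal C^r$ norms of these functions sum to $O(h_+^{s-r}\log n)=o(1)$ for $r<s$. Their derivatives of any order $r$ are $o(h^{-r})$, also after summation over the coarser scales. This gives the regularity claim.

**(d)** Let $x_Q$ be uniform in $Q\cap X$ and let $\epsilon_Q$ be uniform signs, all independent. Put
$$R_h=n^{-1/2}\sum_Q\epsilon_Q\,|Q\cap X|^{1/2}\,\Delta_h\delta_{x_Q}.$$
By the criterion, $R_h$ always has size $\tau(h)$ at scale $h$. For a linear form $L$,
$$\mathbb E\,L\big(\Delta_h(\mu^i_n-\mu)\big)^2\le\frac Mn\int_XL(\Delta_h\delta_x)^2\,dx=M\,\mathbb E\,L(R_h)^2.$$
Define $R_h'$ in the same way on $Y$, independently. For $h<h_+$, take $Z_h=\xi_h+(R_h,R_h')$. For $h_+$, take $Z_{h_+}=\xi_{h_+}+\sum_{h\ge h_+}(R_h,R'_h)$ with independent summands. In the latter case, Cauchy–Schwarz over the scales costs a factor $O(\log n)$. ∎

## Appendix C. Algorithm and computational bounds

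Fix a small $\delta>0$ and put $\kappa=n^{-\delta}$. A computation is *fast* if it takes time $O(n^{1+C\delta})$, where the exponent $C$ depends only on $d$. All accuracies below have the form $n^{-P}$. Increasing $P$ increases a polynomial degree $p$, which affects the running time only through constants.

### C.1 Meshes

At level $j\ge0$, triangulate $[-2,2]^d$ by the hyperplanes $x_a\in2^{-j}\mathbb Z$ and $x_a\pm x_b\in2^{1-j}\mathbb Z$. These triangulations are nested and conforming, and they cut each dyadic cube into $d!$ congruent simplices.

Take coordinates in which $r_0[-1,1]^d\subset X$, and let $p_X$ be the gauge of $X$. For $\|\omega\|_\infty=1$, define
$$\Psi(t\omega)=r_0t\,\omega\quad(0\le t\le1),\qquad\Psi(t\omega)=\Big((2-t)r_0+\frac{t-1}{p_X(\omega)}\Big)\omega\quad(1\le t\le2).$$
This is a bi-Lipschitz map from the cube onto $\bar X$, and a smooth diffeomorphism on each closed simplex of level $0$. Meshes and piecewise polynomials are understood in these coordinates, and likewise on $Y$.

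Suppose that $1/n\le h_-\le h_+$ and $h_+^{-d}\lesssim n$. Given a set $Z\subset\bar X$ of $O(n)$ points, possibly empty, put
$$\ell(x)=\min\big(h_+,\ h_-+\operatorname{dist}(x,Z)\big).$$
Split a dyadic cube whenever its side exceeds the value of $\kappa\ell$ at its centre. A split cube either has side larger than $\kappa h_+$ or lies within $C/\kappa$ side lengths of $Z$. So the tree has $L=O(\log n)$ levels and $O(n\kappa^{-d}L)$ cubes, and building it is fast. Each leaf has side $\lesssim\kappa\ell$ and $\gtrsim n^{-2}$.

A *table* is a function that is a polynomial of degree $p$ on each simplex of each leaf. Call a smooth function $w$ *tame* if
$$|D^rw|\le C_rn^B\ell^{-r}\quad\text{for all }r,$$
with $B$ independent of $r$. Interpolating a tame function gives a table with error $O(n^B\kappa^{p+1})$, and the error on first derivatives is $O(n^{B+1}\kappa^p)$. Call $w$ *computable* if it is tame and, for every $P$, a table with uniform error at most $n^{-P}$ can be found by a fast computation.

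Sums, products and derivatives of computable functions are computable. Indeed, these operations preserve tameness, act leaf by leaf, and amplify errors by a power of $n$ that does not depend on $p$. Integrals are obtained to accuracy $n^{-P}$ by integrating tables, with the Jacobian of $\Psi$ interpolated as well.

### C.2 Linear solves

The next lemma uses multilevel preconditioning (Bramble et al., 1990; Dahmen and Kunoth, 1992). A polylogarithmic condition number suffices here, and it has a short proof.

**Lemma 10.** *Let $A$ satisfy the hypotheses preceding (4) with $h=h_+$. If $A,G,\alpha$ are computable and $\int\alpha=0$, then the solution of (4) has a computable gradient.*

**Proof.** Normalize $w$ to have mean zero. The energy estimate, together with (6) on balls of radius $\ell(x)/2$, shows that $w$ is tame.

Let $\Omega_j$ be the union of the level-$j$ cubes of the tree. Let $W_j$ be the space of continuous piecewise polynomials of degree $p$ and level $j$ that vanish outside $\Omega_j$. Put $W=\sum_{j\le L}W_j$.

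*Approximation.* Let $I_j$ be Lagrange interpolation at level $j$. Consider a level-$j$ node in the closure of the complement of $\Omega_j$. It belongs to a level-$(j-1)$ cube contained in a leaf, so the value of $(I_j-I_{j-1})w$ there is $O(n^B\kappa^{p+1})$. Set these values to zero in
$$I_Lw=I_0w+\sum_{j\geq1}(I_j-I_{j-1})w.$$
The result lies in $W$ and is within $O(n^{B+3}\kappa^p)$ of $w$ in $H^1$.

*Conditioning.* Generate $W$ by the nodal bases of all the $W_j$, those of level $j$ being multiplied by $2^{j(d/2-1)}$. If $\zeta$ has a coefficient vector $\mathbf c$, then $\|\nabla\zeta\|_2^2\lesssim L|\mathbf c|^2$.

For the converse, attach to each level-$j$ node an adjacent level-$j$ simplex, chosen outside $\Omega_{j+1}$ when possible. Define $Q_j\zeta$ at that node as the value of the $L^2$ projection of $\zeta$ onto polynomials on that simplex. The operator $Q_j$ is local, is bounded in $L^2$ and preserves constants. Poincaré's inequality gives
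$$\|\zeta-Q_j\zeta\|_2\lesssim2^{-j}\|\nabla\zeta\|_2.$$
Outside $\Omega_{j+1}$, any $\zeta\in W$ coincides with a continuous piecewise polynomial of level $j$, so $Q_j\zeta=\zeta$ there. Hence $(Q_j-Q_{j-1})\zeta\in W_j$ and $Q_L\zeta=\zeta$. For $\zeta$ of mean zero, this decomposition has $|\mathbf c|^2\lesssim L\|\nabla\zeta\|_2^2$.

The nonzero eigenvalues of the stiffness matrix therefore lie in $[1/(CL),CL]$.

*Cost.* Replace the data by accurate tables, keeping $A$ symmetric and $\alpha$ of mean zero. The Galerkin system is then consistent. Each leaf meets $O(L)$ generators, so assembling and applying the matrix is fast. Gradient descent reaches accuracy $n^{-P}$ in $O(L^2\log n)$ steps.

Céa's lemma and the energy estimate make the $H^1$ error an arbitrarily small power of $n$. Comparing with the interpolant of $w$ on each leaf, an inverse inequality does the same for the uniform error of the gradient. ∎

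**Lemma 11.** *Let $(f,g)$ be $h_+$-regular, and suppose that $\ell_X\lesssim\ell_Y\circ T$. If $f$, $T$ and the perturbations $\xi_1,\dots,\xi_k$ are computable, then so is each $\partial_IT$. Moreover, $\Lambda_k(\xi_1,\dots,\xi_k)$ can be found to accuracy $n^{-P}$ by a fast computation.*

**Proof.** The fluxes are computable by Lemma 10. The matrix $DT$ is uniformly elliptic, so its inverse is computable.

The functions $(D^qb_i)\circ T$ are tame, by Proposition 4 and the assumption on $\ell_X$. Their nodal values are read from the tables, after retracting the approximate value of $T$ radially onto $\bar Y$ if necessary. So they are computable too.

Recursion (8) and Lemma 10 now give each $\partial_IT$. Finally, apply Leibniz's rule to $\frac12\int|x-T_t|^2f_t$. ∎

### C.3 The nonlinear solve

**Lemma 12.** *Let $\pi,\pi'$ be probability measures that satisfy the size and regularity claims of Lemma 5(b) at all scales $h\ge h_+$. Suppose that each $P_h(\pi,\pi')$ is computable for $\ell\equiv h$. Then the optimal map of $P_{h_+}(\pi,\pi')$ and its inverse are computable for $\ell\equiv h_+$.*

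**Proof.** By symmetry we treat only the map itself. We take $\delta$ small enough that $\kappa\ge h_+$.

*Step 1. The coarse scale $h\asymp\kappa$.* Write $(f,g)=P_h(\pi,\pi')$, with potentials $u_\star,v_\star$, and let $e=n^{-P}$. Tables now have $O(\kappa^{-2d})$ coefficients. For large $p$, the potentials and the cost have piecewise polynomial approximations with error at most $e$. Let $\tilde c$ be that of the cost.

Maximize $\int uf+\int vg$ over tables whose nodal values are bounded by a large constant, subject to $u+v\le\tilde c$. The feasible set contains a ball of constant radius around $u=v=-1$.

On a pair of simplices, deciding whether $u+v\le\tilde c+e$ is a semialgebraic problem of fixed size. By the Tarski–Seidenberg theorem, it takes $O(1)$ operations. If the answer is negative, $O(\log n)$ subdivisions locate a point where $u+v>\tilde c$. This is a weak separation oracle, so the ellipsoid method (Grötschel et al., 1988) runs in time polynomial in $\kappa^{-d}$ and $\log n$. It returns $u,v$ such that
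$$F:=c-u-v+Ce\ge0,\qquad\int F(x,T(x))f(x)\,dx\lesssim e.$$

On each simplex, $|\nabla u|\lesssim\kappa^{-2}$ and $|D^2u|\lesssim\kappa^{-4}$. Since $F\ge0$, at distance at least $r$ from the faces we have
$$|\nabla_xF|\lesssim F/r+\kappa^{-4}r.$$
The remaining points have measure $O(r\kappa^{-2})$. Also $(\nabla_xF)(x,T(x))=\nabla u_\star(x)-\nabla u(x)$. Taking $r=\sqrt e$ gives
$$\|\nabla u-\nabla u_\star\|_{L^1}\lesssim\kappa^{-4}\sqrt e.$$
Comparison with the interpolant of $u_\star$ and an inverse inequality give a uniform bound $\kappa^{-C}\sqrt e$. So $T$ is computable.

*Step 2. Refinement.* Pass from $h$ to a dyadic $h'\asymp\max(h_+,h^{1+s/2})$. The segment from $P_h(\pi,\pi')$ to $P_{h'}(\pi,\pi')$ consists of $h'$-regular pairs. Its direction has size $h^{s+1}$ at scale $h'$. By Theorem 6, along the whole segment,
$$\|\partial_t^kT_t\|_\infty\prec h'\,(h^{s+1}/h')^k\lesssim\kappa^{ks/2}.$$
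A Taylor polynomial of constant order thus gives $T_1$ to accuracy $n^{-P}$. Its coefficients are computable from $T_0$ by Lemma 11, with $\ell\equiv h'$. The scale $h_+$ is reached in a number of steps that is bounded independently of $n$. ∎

### C.4 End of the proofs of Theorems 1 and 2

**(Sampling)** We work on $\mathcal E$. At each scale, a sample point contributes to $O(1)$ of the moments $\int\chi_zm_z\,d\mu_n^i$. Each of the $O(n)$ matrices $\Gamma_z$ needed is obtained by quadrature on $O(\kappa^{-d})$ simplices. So Lemma 12 applies, and gives the pilot map $\hat T$, its inverse and $\mathrm{OT}(\hat f,\hat g)$.

Let $Z_Y$ be the set of all samples from $\nu$. Let $Z_X$ consist of the samples from $\mu$ and of approximations, within $h_-$, of the points of $\hat T^{-1}(Z_Y)$. Then $\ell_X\lesssim\ell_Y\circ\hat T$.

For $h<h_+$, the pair $\hat\xi_h^i$ is smooth at scale $h$ and is supported where $\ell\lesssim h$. The pair $\hat\xi^i_{h_+}$ is smooth at scale $h_+$. So all the arguments in (3) are computable, and Lemma 11 evaluates its $O(\log^Kn)$ terms.

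Choosing $\delta$ small completes the proof of Theorem 2. Item 3 of Theorem 1 follows by taking $\gamma'$ close to $\gamma_\star$.

**(Exact integral)** Take $h_+\asymp\varepsilon^{1/(2s+2)+\delta}$ and $n=h_+^{-d}$. All the moments defining $P_h(\mu,\nu)$ for $h\ge h_+$ are obtained with $O(n)$ oracle calls. Lemma 12 gives $\mathrm{OT}(P_{h_+}\mu,P_{h_+}\nu)$, whose bias is $O(\varepsilon)$ by Lemma 5(b).

**(Evaluation)** Take $h_+\asymp\varepsilon^{1/s}$ and $n=h_+^{-d}$. Interpolate $f$ and $g$ with degree $\lceil s\rceil$ on the uniform mesh of side $h_+$, and normalize. This uses $O(n)$ evaluations and gives densities $\tilde f,\tilde g$ with uniform error $O(h_+^s)$.

For $h\ge h_+$, the $r$-th derivatives of $P_h(\tilde f-f)$ are $O(h_+^sh^{-r})$. By the criterion of Appendix B, $(\tilde f,\tilde g)$ inherits the size and regularity claims of Lemma 5(b). Its moments are computed by quadrature on the mesh of side $\kappa h_+$, so Lemma 12 applies.

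Finally, $P_{h_+}(\tilde f,\tilde g)$ is uniformly within $O(h_+^s)$ of $(f,g)$. By (1), the two costs differ by $O(\varepsilon)$.

The optimality claims of Theorem 1 follow from Theorem 3. ∎

## Appendix D. Unknown or nonsmooth supports

With $t=m+3$, the next result applies under the regularity of the potentials used by Vacher et al. (2021).

**Proposition 13.** *Let $t>\max(2,d/2)$. Let $\mu$ be supported in a convex body $\bar X\subset[0,1]^d$, and let $\nu=(\nabla\phi)_\#\mu$ be supported in $[0,1]^d$, where $\phi\in\mathcal C^t(\bar X)$ and $D^2\phi\succ0$ on $\bar X$.*

*Without knowledge of the supports, mean error $\varepsilon$ is reached with $\tilde O(\varepsilon^{-2})$ samples in time $\tilde O(\varepsilon^{-\max(2,4d/t)})$. With exact integrals, the time is $\tilde O(\varepsilon^{-4d/t})$. The constants depend on $\phi$ and $X$.*

**Proof.** Extend $\phi$ to a compactly supported $\mathcal C^t$ function. Its Hessian is uniformly positive on a neighbourhood of $\bar X$. Choose finitely many closed balls $\bar B(z_i,r_i)\supset\bar X$ whose intersection lies in this neighbourhood. Adding a large multiple of
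$$\sum_i\big(|x-z_i|^2-r_i^2\big)_+^{\lceil t\rceil+1}$$
makes $\phi$ strongly convex on $\mathbb R^d$ without changing it on $\bar X$. This function and its conjugate give optimal potentials $u_\star,v_\star\in\mathcal C^t([0,1]^d)$ that satisfy $u_\star+v_\star\le c$ everywhere.

Let $E_j$ be the $L^2$ projection onto piecewise polynomials of degree $\lceil t\rceil$ on dyadic cubes of side $2^{-j}$. Put $E_{-1}=0$ and choose $J$ with $2^{-Jt}\asymp\varepsilon$. Maximize $\int u\,d\mu_n+\int v\,d\nu_n$ over $u,v$ in the range of $E_J$, subject to $u+v\le c$ and
$$\|(E_j-E_{j-1})w\|_2\le2^{-jt}\log(1/\varepsilon)\qquad(w\in\{u,v\},\ 0\le j\le J).$$
For small $\varepsilon$, the pair $(E_Ju_\star-C\varepsilon,E_Jv_\star)$ is feasible. So the population version of this problem has value $\mathrm{OT}+O(\varepsilon)$. By Cauchy–Schwarz at each level, the expected supremum of the sampling error over the feasible set is
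$$\lesssim n^{-1/2}\log(1/\varepsilon)\sum_j2^{-jt+jd/2}\lesssim n^{-1/2}\log(1/\varepsilon).$$

The objective is assembled in time $\tilde O(n+D)$, where $D\asymp\varepsilon^{-d/t}$ is the number of variables. The feasible set contains a ball of radius $\varepsilon^C$. With the oracle of Lemma 12, the ellipsoid method takes $\tilde O(D^2)$ steps, each of cost $\tilde O(D^2)$. ∎

**Remark 14 (Some hypothesis on the supports is necessary).** Take $\asymp\rho^{1-d}$ disjoint caps of height $\rho^2$ in the unit ball, and group them in pairs. Remove one cap of each pair at random, and let $\mu$ be uniform on the resulting convex body. Let $\nu$ be either $\mu$ or the uniform measure for the opposite choice of caps.

In the first case the cost is $0$. In the second, a mass $\gtrsim\rho^2$ must move by $\gtrsim\rho^2$, so the cost is $\gtrsim\rho^6$. The two experiments can be coupled to agree unless some pair of caps is hit by both samples, which has probability $O(n^2\rho^{d+3})$.

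Over unknown convex supports, the minimax error is therefore $\gtrsim n^{-12/(d+3)}$, even for constant densities.
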